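\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\title[Categorical local Langlands for complex groups]{The categorical local Langlands correspondence \\ over the twistor-$\mathbb{P}^1$ for complex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\G{\mathbb{G}}
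\newcommand\PP{\mathbb{P}}
\newcommand\LL{\mathbb{L}}
\newcommand\D{\mathcal{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\cH{\mathcal{H}}
\newcommand\cC{\mathcal{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cY{\mathcal{Y}}
\newcommand\bG{\mathbf{G}}
\newcommand\hG{\widehat{G}}
\newcommand\hB{\widehat{B}}
\newcommand\hT{\widehat{T}}
\newcommand\hH{\widehat{\mathcal{H}}}
\newcommand\hC{\widehat{C}}
\newcommand\hg{\widehat{\mathfrak{g}}}
\newcommand\hb{\widehat{\mathfrak{b}}}
\newcommand\htt{\widehat{\mathfrak{t}}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fm{\mathfrak{m}}
\newcommand\tL{\widetilde{L}}
\newcommand\tB{\widetilde{B}}
\newcommand\Bun{\mathrm{Bun}}
\newcommand\Par{\mathrm{Par}}
\newcommand\Div{\mathrm{Div}}
\newcommand\LS{\mathrm{LS}}
\newcommand\St{\mathrm{St}}
\newcommand\an{\mathrm{an}}
\newcommand\la{\mathrm{la}}
\newcommand\bd{\mathrm{bd}}
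\newcommand\aff{\mathrm{aff}}
\newcommand\Betti{\mathrm{Betti}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove a categorical local Langlands equivalence for all complex reductive groups in Scholze's geometrisation over the twistor-$\PP^1$: the bounded part of $\D(\Bun_G)$ is equivalent to ind-coherent sheaves on the stack of $L$-parameters, in a family over all infinitesimal characters. For real groups, we show that the same statement follows from the Betti conjecture of Ben-Zvi and Nadler.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The conjecture of Fargues and Scholze \cite{FS} describes sheaves on the stack of bundles on the Fargues--Fontaine curve through coherent sheaves on a stack of $L$-parameters. In \cite{Sch}, Scholze constructed archimedean versions of both stacks. For a reductive group $\bG$ over $\R$, these are a stack $\Bun_\bG$ of bundles on the twistor-$\PP^1$, which contains $*/\bG(\R)^\la$ as an open substack, and a stack $\Par_\bG$ of torsors on $\Div^1$ under the $L$-group. He proposed to view the real local Langlands correspondence as a geometric Langlands correspondence between the two. Recently, Caleca and Hauck \cite{CH} showed that for $\G_m$ this geometry recovers local class field theory.

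For quasi-split $\bG$, we take the expected categorical correspondence in the form
\begin{equation}\label{eq:conj}
\D(\Bun_\bG)^\bd\cong \IndCoh(\Par_\bG)\;.
\end{equation}
Here $\bd$ denotes the bounded part over the Harish-Chandra centre, the range in which Scholze compares locally analytic representations with $(\mathfrak{g},K)$-modules. As in \cite{FS}, the spectral side uses ind-coherent sheaves. Both sides are made precise in Definitions \ref{def:bd} and \ref{def:par}. We establish \eqref{eq:conj} for every reductive group over the local field $\C$.

\begin{thm}\label{thm:complex}
Let $G_0$ be a connected reductive group over $\C$ and $\bG=\operatorname{Res}_{\C/\R}G_0$. There is an equivalence
\[
\LL:\D(\Bun_\bG)^\bd\xrightarrow{\cong}\IndCoh(\Par_\bG)
\]
which is linear over the Harish-Chandra centre.
\end{thm}

On the open stratum, this gives a statement about representations. The second assertion below is spelled out in Section \ref{sec:final}.

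\begin{cor}\label{cor:reps}
The bounded part of the derived category of locally analytic representations of $G_0(\C)$ embeds fully faithfully into $\IndCoh(\Par_\bG)$. Families of principal series with dominant parameter are sent to pushforwards from the stack of Borel-valued $L$-parameters.
\end{cor}

There is an older approach to real groups through the twistor-$\PP^1$, due to Ben-Zvi and Nadler \cite{BN13}, \cite[\S4.9]{BN18}. Their conjecture relates Betti sheaves on bundles with a Borel reduction at $\infty$ to coherent sheaves on a stack of local systems with a Borel reduction. It sees only the exponential of the infinitesimal character. Theorem \ref{thm:complex} is a consequence of the following comparison between the two approaches.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro-real}
Let $\bG$ be a connected reductive group over $\R$. Every equivalence of the kind conjectured by Ben-Zvi and Nadler, in the sense of Definition \ref{def:betti}, descends to an equivalence \eqref{eq:conj}.
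\end{thm}

For complex groups, we obtain the Betti equivalence from the theorem of Dhillon and Taylor \cite{DT1,DT2}, which extends Bezrukavnikov's equivalence \cite{Bez} to arbitrary monodromy. Near a regular infinitesimal character, \eqref{eq:conj} is then essentially a combination of known results. On the automorphic side one applies Beilinson--Bernstein localisation \cite{BB} in its analytic form \cite{HT}, \cite[\S IV]{Sch}. On the spectral side one applies the classification of logarithmic connections by Levelt filtrations \cite{Boa}. At a single singular integral character, the closest results are the parabolic forms of Bezrukavnikov's equivalence in \cite{BL,CD}.

Two difficulties arise when all infinitesimal characters are treated at once. First, neither of the two comparisons above is an equivalence along the singular locus. Following the Barr--Beck approach to localisation of \cite{BN19}, we therefore regard the dominant weights as a flat cover of the space of infinitesimal characters. Each side of \eqref{eq:conj} then becomes a category of comodules over a coalgebra in a Hecke category.

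The second difficulty is to match the two coalgebras. One of them encodes intertwining operators, while the other is the structure sheaf of a groupoid over the stack of logarithmic connections. We do not compute the automorphic coalgebra directly. We only determine its stalks, and deduce that its action on the Whittaker object defines a $\G_m$-gerbe on the space of infinitesimal characters. This gerbe is trivial by the Oka--Grauert principle. Grothendieck duality then turns a trivialisation into an isomorphism of coalgebras (Theorem \ref{thm:rigid}).

The results have two limits. For general real groups, \eqref{eq:conj} remains conditional on the Betti conjecture; see \cite{Che} for recent work on an unramified form of that conjecture. Also, we do not prove compatibility with Hecke operators over all of $\Div^1$; see Remark \ref{rem:hecke}.

Section 2 sets up the rings, stacks and Hecke categories that we use. Sections 3 and 4 construct the automorphic and the spectral coalgebra, and Section 5 compares them. Section 6 deduces the results stated above.

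\bigskip

\noindent\textbf{Notation and conventions.}
We write $G$ for the complexification of $\bG$, and $B=TN$ for a Borel subgroup whose roots are the negative ones. The dual group is $\hG\supset\hB\supset\hT$, where $\hB$ also has the negative roots. Let $\htt=\mathfrak{t}^*$ and $\fc=\htt/\!/W$, so that $\cO(\fc)$ is the Harish-Chandra centre. The letter $\alpha$ denotes a positive root of $\hG$, viewed as a function on $\htt$. A weight $\lambda$ is \emph{dominant} if no $\alpha(\lambda)$ is a negative integer.

Categories are $\C$-linear, stable and presentable, and functors preserve colimits. Analytic stacks are taken over $\C_{\mathrm{gas}}$. For a group $J$, we write $J^\wedge$ for its formal completion at $1$. Fibre products of algebraic stacks are derived, and $\IndCoh$ of a noetherian stack is the ind-completion of its bounded coherent category.

\section{Recollections and set-up}

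\subsection{Infinitesimal characters}

Fix a $W$-invariant hermitian norm on $\htt$ and a closed ball $K$ around $0$. Let $\cO(K)$ be the ring of germs of holomorphic functions along $K$, and put
\[
A\coloneqq\cO(K)^W\;,\qquad R\coloneqq\cO(K)\big[(\alpha+n)^{-1}:\alpha>0,\ n\geq 1\big]\;.
\]
Thus $\Spec A$ is a bounded piece of $\fc$, and $\Spec R$ is the dominant locus above it. We view $R$ as an $\cO(\hT)$-algebra through $\lambda\mapsto\exp(2\pi i\lambda)$. Let $(\lambda,\lambda')$ be the coordinates on $\Spec R\otimes_AR$, and let $R_w$ be the quotient of $R\otimes_AR$ defined by $\lambda=w\lambda'$. It is a localisation of either factor.

\begin{lem}\label{lem:rings}
\begin{enumerate}
\item The rings $A$ and $R$ are regular noetherian domains. The map $\cO(\fc)\to A$ is flat and the map $\cO(\hT)\to R$ is regular.
\item The map $A\to R$ is faithfully flat and finitely presented. The scheme $\Spec R\otimes_AR$ is reduced and is the union of the $\Spec R_w$.
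\item We have $\Pic(A)=\Pic(R)=0$ and $H^2_{\mathrm{fppf}}(A,\G_m)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $\cO(K)$ is noetherian by \cite{Fri}. Its maximal ideals are the points of $K$, and its completion at such a point agrees with those of $\htt$ and of $\hT$. Moreover, $\cO(K)=A\otimes_{\cO(\fc)}\cO(\htt)$ is finite free over $A$. This gives (1).

Almost all $\alpha+n$ are units in $\cO(K)$, and every $W$-orbit in $\htt$ over a field contains a dominant weight. Since $A\to R$ is generically Galois with group $W$, we get (2).

Both $K$ and $K/W$ have a basis of contractible Stein neighbourhoods. By the Oka--Grauert principle, line bundles and Azumaya algebras over $\cO(K)$ and $A$ are trivial. By regularity, $\Pic(\cO(K))\to\Pic(R)$ is onto and $H^2(A,\G_m)$ is torsion. Gabber's theorem represents each torsion class by an Azumaya algebra, see \cite[Ch.\ 3--4]{CTS}. This proves (3).
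\end{proof}

We write $\Mod_A$ for modules over the abstract ring $A$, and $\D_K$ for gaseous modules over $A$ with its natural condensed structure. The functor $\Mod_A\to\D_K$ is fully faithful and preserves compact objects. Hence $\cC\to\cC\otimes_A\D_K$ is fully faithful for every $A$-linear category $\cC$.

A \emph{descent pair} is an $A$-linear adjunction $F:\cC\rightleftarrows\cC':F'$, with $\cC'$ linear over $R$, such that the unit and the $R$-action on $F$ induce an isomorphism $\id\otimes_AR\to F'F$. Descent pairs are stable under $-\otimes_A\D_K$.

\begin{lem}\label{lem:descent}
In a descent pair, $F$ is comonadic. For the comonad $C=FF'$, the comultiplication and the action of $R$ between the two factors induce an isomorphism
\begin{equation}\label{eq:galois}
C\otimes_AR\xrightarrow{\cong}C\circ C\;.
\end{equation}
\end{lem}
\begin{proof}
The map $A\to R$ is descendable by Lemma \ref{lem:rings}(2) and \cite[\S3]{Mat}. So $\id_\cC$ lies in the thick subcategory generated by the functors $F'F(-)\otimes_AM$ with $M\in\Mod_A$. It follows that $F$ is conservative, and that the Tot-tower of any $F$-split cosimplicial object is pro-constant. Therefore $F$ preserves the limit of such an object, and the Barr--Beck--Lurie theorem applies. For \eqref{eq:galois}, compose $\id\otimes_AR\cong F'F$ with $F$ and $F'$.
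\end{proof}

\subsection{The stack $\Bun_\bG$}

We use the following facts about analytic stacks from \cite{Sch}.
\begin{itemize}
\item[(S1)] For a manifold $M$ and an analytic stack $X$, one has $\D(M^\Betti\times X)\cong\Shv(M)\otimes\D(X)$; see \cite[Cor.\ II.1.2]{Sch}.
\item[(S2)] For a complex manifold $M$, the stack $M^\Betti$ is the quotient of $M$ by the overconvergent neighbourhood of the diagonal \cite[Thm.\ II.3.1]{Sch}. Pullback to the quotient by the formal neighbourhood is fully faithful, also after taking the product with an analytic stack. This is the holomorphic Poincar\'e lemma; see \cite[\S II]{Sch}.
\item[(S3)] By GAGA, $G^\an/B^\an$ is the algebraic flag variety.
\end{itemize}

A \emph{$G(\C)$-space} will mean a topological stack $Y$ with an action of $G(\C)$, where $Y$ is locally the quotient of a manifold by a Lie group. We put $Y_G\coloneqq Y^\Betti/G^\an$.

Let $\cY$ be the $G(\C)$-space of $\bG$-bundles on the twistor-$\PP^1$ with a trivialisation of the fibre at $\infty$. Families of twistor lines are defined as pushouts \cite[Def.\ 2.4]{CH}. A bundle on such a family is thus a continuous family of bundles together with a lift of its fibre at $\infty$ to the test algebra. This gives the presentation
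\[
\Bun_\bG=\cY_G\;,
\]
which is all that we need about $\Bun_\bG$. The trivial bundle defines the open subspace $\bG(\R)\backslash G(\C)$ of $\cY$. The corresponding open substack of $\Bun_\bG$ is $*/\bG(\R)^\la$ by \cite[Lem.\ 2.12]{CH}.

The category $\D(Y_G)$ is linear over $\cO(\fc)$, as we recall in Lemma \ref{lem:bb}. In gaseous vector spaces, $A$ is an idempotent $\cO(\fc)$-algebra.

\begin{defi}\label{def:bd}
Let $\D(Y_G)_K$ be the category of modules over this idempotent algebra in $\D(Y_G)$. The \emph{bounded part} of $\D(Y_G)$ is $\D(Y_G)^\bd\coloneqq\lim_K\D(Y_G)_K$.
\end{defi}

\subsection{Hecke categories}\label{ss:hecke}

Let $\tB$ be the universal cover of $B(\C)$. It is contractible, so $\Shv(Y/\tB)$ is the full subcategory of sheaves on $Y$ which are locally constant along $B(\C)$-orbits. The \emph{finite Hecke category}
\[
\cH\coloneqq\Shv(\tB\backslash G(\C)/\tB)
\]
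acts on it from the right by $!$-convolution. The unit $\delta$ of $\cH$ is the $!$-pushforward of $\omega_{\tB}$, which is an idempotent algebra in $\Shv(G(\C))$. For $w\in W$, let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the universal local system on the Bruhat cell of $w$, shifted by $\ell(w)$ relative to $\delta$.

The sheaves on the closed cell form a monoidal subcategory, which monodromy identifies with $\cQ\coloneqq\QCoh(\hT)$. We modify this identification by $s\mapsto zs^{\pm1}$, where $z=\exp(2\pi i\rho)$ is central in $\hG$. The sign is the one for which Lemma \ref{lem:twist} holds.

On the dual side, let $\St\coloneqq\hB/\hB\times_{\hG/\hG}\hB/\hB$ and $\hH\coloneqq\IndCoh(\St)$. This is a rigid monoidal category under convolution. It receives a monoidal functor from $\cQ$ and acts on $\QCoh(\hB/\hB)$ from either side. Let
\[
\LS\coloneqq({}^L\bG\smallsetminus\hG)/\hG\longrightarrow\hG/\hG\;,\qquad y\mapsto y^2\;,
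\]
where ${}^L\bG=\hG\rtimes\operatorname{Gal}(\C/\R)$. This is the stack of twisted local systems on the M\"obius band $\R\PP^2\smallsetminus\infty$, with its boundary monodromy.

\begin{defi}\label{def:betti}
A monoidal functor $\Phi:\cH\to\hH$ under $\cQ$ is \emph{admissible} if the following holds for every $w\in W$: the object $\Phi(\Delta_w)$ is a coherent sheaf in degree $0$ without $\cO(\hT)$-torsion, and $\cO*\Phi(\Delta_w)\cong\cO$ in $\QCoh(\hB/\hB)$.

A \emph{Betti equivalence} for $\bG$ consists of an admissible $\Phi$ and a $\Phi$-linear equivalence
\[
\Psi:\Shv(\cY/\tB)\xrightarrow{\cong}\IndCoh(\LS\times_{\hG/\hG}\hB/\hB)\;.
\]
\end{defi}

Up to the normalisation by $z$, Ben-Zvi and Nadler predict such a $\Psi$ which is even linear over the affine Hecke category. The functor $\Phi$ is then the restriction of the equivalence of \cite{DT2}, which is admissible by Lemma \ref{lem:admissible}.

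Finally, let $\cM$ be any monoidal category under $\cQ$, and put
\[
\cM_R\coloneqq\End_{\cM\otimes\Mod_A}(\cM\otimes_\cQ\Mod_R)\cong\cM\otimes_{\cQ\otimes\cQ}\Mod_{R\otimes_AR}\;.
\]
The equivalence is given by evaluation on $1\otimes R$. The monoidal category $\cM_R$ is functorial in $\cM$. For every right $\cM$-module $\cC$, it acts $A$-linearly on
\[
\cC\otimes_\cQ R\coloneqq\cC\otimes_\cQ\Mod_R=\cC\otimes_\cM(\cM\otimes_\cQ\Mod_R)\;.
\]

\section{Localisation on $\Bun_\bG$}

In this section we recover $\D(Y_G)_K$ from the $\cH$-module $\Shv(Y/\tB)$.

\begin{thm}\label{thm:aut}
There is a coalgebra $C\in\cH_R$ which satisfies \eqref{eq:galois}, is compatible with shrinking $K$, and has the following properties.
\begin{enumerate}
\item For every $G(\C)$-space $Y$, there is a descent pair
\[
\Loc:\D(Y_G)_K\rightleftarrows\Shv(Y/\tB)\otimes_\cQ R\otimes_A\D_K:\Sec
\]
whose comonad is the action of $C$.
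\item The object $C$ has a finite filtration with graded pieces $\Delta_w\otimes_{\cO(\hT)}R_w$, one for each $w\in W$.
\end{enumerate}
\end{thm}

We need three lemmas. The first two are a relative form of Scholze's analytic localisation theorem \cite[\S IV]{Sch}, and we include their derivation. Consider the correspondence
\[
Y_G\xleftarrow{\ p\ }Y^\Betti/B^\an\xrightarrow{\ q\ }Y_T\coloneqq Y^\Betti/(B^\an/N^\wedge)\;.
\]
The functor $q^*$ has a left adjoint $q_\sharp$, given by $\fn$-homology. The stack $Y_T$ is a $T^\wedge$-gerbe over $Y^\Betti/(B^\an/B^\wedge)$, so $\D(Y_T)$ is linear over $\cO(\htt)$. We normalise this structure so that the point $\lambda$ corresponds to the character $\lambda-\rho$ of $T^\wedge$.

\begin{lem}\label{lem:bb}
The category $\D(Y_G)$ and the adjunction $q_\sharp p^*\dashv p_*q^*$ are linear over $\cO(\fc)$, naturally in $Y$. The map $\id\otimes_{\cO(\fc)}\cO(\htt)\to p_*q^*q_\sharp p^*$ is an isomorphism.
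\end{lem}
\begin{proof}
Consider the algebraic correspondence $*/G\leftarrow */B\rightarrow */(B/N^\wedge)$ over $*/(G/G^\wedge)$. On the fibre over the base point, it induces localisation and global sections between $U(\mathfrak{g})$-modules and weakly $T$-equivariant $D$-modules on $G/N$. These functors are equivariant for $G/G^\wedge$ and linear over $\cO(\fc)$. Their monad is $-\otimes_{\cO(\fc)}\cO(\htt)$ by the Beilinson--Bernstein theorem in the form of \cite{BN19}.

By (S3), our correspondence is the base change of the algebraic one along
\[
Y^\Betti/(G^\an/G^\wedge)\longrightarrow */(G/G^\wedge)\;.
\]
Pushforward along a flag bundle and Lie algebra homology commute with base change, so the assertions follow.
\end{proof}

\begin{lem}\label{lem:twist}
The category of gaseous $\cO(K)$-modules in $\D(Y_T)$ is equivalent to
\[
\Shv(Y/\tB)\otimes_\cQ\Mod_{\cO(K)}\otimes_A\D_K\;,
\]
naturally in $Y$ and $K$.
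\end{lem}
\begin{proof}
Let $\Lambda$ be the kernel of $\exp:\mathfrak{t}^\an\to T^\an$, and let $\tB^\an=B^\an\times_{T^\an}\mathfrak{t}^\an$. The stacks $Y_T$ and $Y^\Betti/(\tB^\an/B^\wedge)$ are gerbes over $Y'=Y^\Betti/(B^\an/B^\wedge)$, banded by $T^\wedge$ and $\Lambda$ respectively. They come from the two components of the central extension
\[
1\to T^\wedge\times\Lambda\to\mathfrak{t}^\an\to T^\an/T^\wedge\to1\;.
\]
By Cartier duality, sheaves on them are twisted sheaves on $Y'\times\htt$ and on $Y'\times\hT$. The twists are the $\G_m$-gerbes obtained by pushing out along the universal characters.

Over $K$, the character $\lambda-\rho$ of $T^\wedge$ extends to the character $\exp\langle\lambda-\rho,-\rangle$ of $\mathfrak{t}^\an$. The pushout of the extension along the restriction of this character therefore splits. This identifies the first twist with the pullback of the second along $K\to\hT$. With the normalisation of \S\ref{ss:hecke}, that map is $\lambda\mapsto\exp(2\pi i\lambda)$.

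It remains to see that $Y^\Betti/(\tB^\an/B^\wedge)\to(Y/\tB)^\Betti$ induces an equivalence on sheaves. On the \v{C}ech nerves of $Y^\Betti$, pullback is fully faithful in each degree by (S2), and it is the identity in degree $0$. Hence it is an equivalence on totalisations. We conclude by (S1).
\end{proof}

The third lemma is a classical computation. Let $N^+$ be opposite to $N$ and put $\fn_w=\operatorname{Ad}(w)\fn$.

\begin{lem}\label{lem:verma}
Over a field extension of $\C$, let $M=\cO(N^+)$ be the dual Verma module of highest weight $\lambda-\rho$. If $\mu\neq\lambda$ and $w^{-1}\mu$ is dominant, then the weight $\mu-w\rho$ does not occur in $H_*(\fn_w,M)$.
\end{lem}
\begin{proof}
For the nilradical $\fm$ of a Borel subalgebra containing $\mathfrak{t}$, let $\rho(\fm)$ be half the sum of its roots. Write $H_j(\fm)$ for the part of weight $\mu+\rho(\fm)$ in $H_j(\fm,M)$. The homology $H_*(\fn^+,M)$ is a line of weight $\lambda+\rho$, so $H_*(\fn^+)=0$.

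We can pass from $\fn^+$ to $\fn_w$ in steps of the form $\fm=\mathfrak{u}\oplus\mathfrak{g}_\gamma\leadsto\fm'=\mathfrak{u}\oplus\mathfrak{g}_{-\gamma}$, where $\gamma$ and $w^{-1}\gamma$ are positive roots. Then $k=\langle\mu,\gamma^\vee\rangle$ is not a negative integer. The $\mathfrak{sl}_2$-triple $(e,h,f)$ of $\gamma$ acts on $H_j(\mathfrak{u},M)$, with $e$ locally nilpotent. Let $M_+$ and $M_-$ be the weight spaces of this module of weights $\mu+\rho(\fm)$ and $\mu+\rho(\fm')$. They have $h$-weights $k+1$ and $k-1$.

On $M_+$, the operator $ef$ is locally finite with eigenvalues among the numbers $n(k+n)$, $n\geq1$. It is therefore invertible. So $e:M_-\to M_+$ is surjective, $f:M_+\to M_-$ is injective, and $\ker e\cong\operatorname{coker}f$. The Hochschild--Serre spectral sequences now give $H_{j+1}(\fm)\cong H_j(\fm')$ for all $j$. Hence $H_*(\fn_w)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aut}]
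Restrict the adjunction of Lemma \ref{lem:bb} to $K$ and invert the elements $\alpha+n$. By Lemma \ref{lem:twist}, the result is a descent pair $(\Loc,\Sec)$ between the categories in (1).

\emph{The comonad is universal.} For a category $\mathcal{N}$ with an action of $\Shv(G(\C))$, put $\mathcal{N}(Y)=(\Shv(Y)\otimes\mathcal{N})^{G(\C)}$. The face maps in the limit defining invariants have left adjoints, so this construction commutes with colimits and tensor products in $\mathcal{N}$. By (S1) and descent along $Y\times G(\C)\to Y$, it takes the descent pair for $G(\C)$ to the one for $Y$.

For the space $G(\C)$, the target of $\Loc$ is $\mathcal{F}\otimes_\cH\mathcal{P}$, where
\[
\mathcal{F}=\Shv(G(\C))*\delta\;,\qquad\mathcal{P}=\cH\otimes_\cQ R\otimes_A\D_K\;.
\]
Since $\delta$ is idempotent, equivariant functors $\mathcal{F}\to\mathcal{N}$ are the same as objects of $\delta*\mathcal{N}$. Also $\delta*\mathcal{F}=\cH$. Hence equivariant $\D_K$-linear endofunctors of $\mathcal{F}\otimes_\cH\mathcal{P}$ are the same as $\cH\otimes\D_K$-linear endofunctors of $\mathcal{P}$. The comonad is thus a coalgebra $C\in\cH_R\otimes_A\D_K$. It satisfies \eqref{eq:galois} and induces the comonad for every $Y$.

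The Bruhat stratification filters $C$ by the $!$-extensions of its restrictions to the cells. We claim that the stalk of $C$ at $w$ is $R_w[\ell(w)]$, where degrees are counted relative to $\delta$. This gives (2). It also shows that $C$ lies in the full subcategory $\cH_R$, which finishes the proof.

\emph{The stalks.} The object $C$ is $\Loc\Sec(\delta\otimes R)$. Here $\lambda$ acts through the coefficient ring and $\lambda'$ acts through the linear structure on the target of $\Loc$. The overconvergent neighbourhood of the base point in $G/B$ is $N^{+,\dagger}$. So $V=\Sec(\delta\otimes R)$ is the ring of germs along $\{1\}\times K\subset N^+\times\htt$, with the $\alpha+n$ inverted. It is a completion of the dual Verma module $\cO(N^+)\otimes R$ of highest weight $\lambda-\rho$. The stalk at $w$ is the localisation to $R$, in the variable $\lambda'$, of the Chevalley--Eilenberg complex $E=\bigwedge^\bullet\fn_w\otimes V$.

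For $\nu$ in the root lattice, let $E_\nu$ be the part of $E$ of weight $\lambda+\nu-w\rho$. It is a bounded complex of finite free $R$-modules, on which $\lambda'$ acts by $w^{-1}(\lambda+\nu)$. It vanishes unless $\nu\leq0$. The complex $E_0$ is $R[\ell(w)]$, spanned by the top exterior power of $\fn_w\cap\fn^+$, and its localisation is $R_w[\ell(w)]$. For $\nu\neq0$, the complex $E_\nu$ becomes acyclic once all $\alpha(\lambda')+n$ are inverted. This can be checked over residue fields, where it is Lemma \ref{lem:verma}.

It remains to control the completion. Put $h=2\rho^\vee$. For $m>0$, the complex $E$ is the direct sum of finitely many $E_\nu$ and a remainder $E'$, consisting of the series that involve only weights with $h(\nu)\leq-m$. By linearity over $\cO(\fc)$, the operator
\[
\prod_{u\in W}\big(h(w\lambda')-h(u\lambda)\big)
\]
vanishes on the homology of $E'$. On the part of weight $\nu$, it is multiplication by the function $\prod_u h(\lambda+\nu-u\lambda)$. For large $m$, all these functions have absolute value at least $1$ on a fixed neighbourhood of $K$. Dividing Taylor coefficients by them preserves convergence, so the operator has a continuous inverse on $E'$. Hence $E'$ is acyclic, and the claim follows.
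\end{proof}

\section{The stack of $L$-parameters}

We now construct an algebraic model of $\Par_\bG$ over $A$, and then prove the spectral counterpart of Theorem \ref{thm:aut}.

\subsection{Logarithmic connections}

\begin{defi}
For an ordinary $A$-algebra $S$, let $L(S)$ be the groupoid of $\hG$-torsors on $\Spec S[\![t]\!]$ with a lift $\theta$ of $t\partial_t$ whose residue maps to the tautological point of $\fc(S)$. In a trivialisation, $\theta=t\partial_t+a(t)$ and the residue is $a(0)$.
\end{defi}

Let $m$ be an integer bounding all roots on $K$. Then $n+\ad a(0)$ is invertible for $n>m$, and successive gauge transformations give
\begin{equation}\label{eq:trunc}
L\cong\big((\hg[t]/t^{m+1})\times_\fc\Spec A\big)\,\big/\,\hG(\C[t]/t^{m+1})\;.
\end{equation}
So $L$ is an algebraic stack of finite type over $A$, and it is smooth over $\hg/\hG\times_\fc\Spec A$. Put
\[
\tL\coloneqq(L\times_{\hg/\hG}\hb/\hB)\times_{\Spec\cO(K)}\Spec R\;,\qquad Z\coloneqq\tL\times_L\tL\;.
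\]
Let $\pi:\tL\to L$ and $\varpi:Z\to\Spec R\times_{\Spec A}\tL$ be the natural maps.

\begin{lem}\label{lem:springer}
The map $\pi$ has finite Tor-dimension, and $\pi_*\cO=\cO\otimes_AR$. The stack $Z$ is classical. The map $\varpi$ is proper and is an isomorphism over the generic point of $A$. It satisfies $\varpi_*\cO=\cO$ and $\varpi^!\cO\cong\cO$.
\end{lem}
\begin{proof}
The map $\hb/\hB\to\hg/\hG\times_\fc\htt$ is a crepant resolution of rational Gorenstein singularities, and it is an isomorphism over the regular locus. The map $\hb/\hB\to\hg/\hG$ has finite Tor-dimension. The Steinberg stack $\hb/\hB\times_{\hg/\hG}\hb/\hB$ has the expected dimension, so it is classical. All assertions follow by base change, since $L\to\hg/\hG$ is flat.
\end{proof}

To define monodromy over $A$, we extend connections to the affine line. Call a logarithmic connection on a torsor over $\Spec S[t]$ \emph{finite} if every section of every associated vector bundle is killed by a monic polynomial in $\theta$ with coefficients in $A$.

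\begin{lem}\label{lem:algebraise}
Completion at $t=0$ identifies finite $\hG$-connections, with residue as above, with points of $L$. The same holds for $\hB$-connections over $R$-algebras whose residue maps to $\lambda\in\htt(R)$.
\end{lem}
\begin{proof}
Both moduli problems are \'etale stacks that commute with filtered colimits. For formal connections this follows from \eqref{eq:trunc} and its analogue for $\hB$. For finite connections, finiteness can be tested on generators of the bundle attached to a faithful self-dual representation. So we may assume that $S$ is an algebra over a strict henselisation of $A$, with residue field $\kappa$. Any module on which $\theta$ is locally killed by monic polynomials over $A$ is then the direct sum of generalised eigenspaces, indexed by $c\in\kappa$.

Let $M$ be a vector bundle associated with a formal connection. The residue satisfies a monic polynomial over $A$, so each $M/t^nM$ has such a decomposition. For fixed $c$, the summand $(M/t^nM)_c$ stabilises to a finite projective $S$-module $M_c\subset M$. We have $M_{c-n}=0$ for large $n$, and $t:M_{c-1}\to M_c$ is injective with cokernel $(M/tM)_c$. Hence $\bigoplus_cM_c$ is a finite projective $S[t]$-module with completion $M$. This construction is exact and compatible with tensor products.

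Conversely, let $M'$ be a vector bundle associated with a finite connection. It is finitely generated, so $M'_c=(M'/t^nM')_c$ for large $n$. Thus $M'$ is recovered from its completion by the same construction. The lemma follows by Tannaka duality.
\end{proof}

For monic $P\in A[x]$, Weierstrass division assigns an element of $A[x]/P$ to every entire function of $x$, compatibly with identities between such functions. On a finite connection, $\exp(2\pi i\theta)$ is therefore a well-defined tensor automorphism. It commutes with $t$, because $\theta t=t(\theta+1)$. Taking the fibre at $t=1$ defines the \emph{monodromy map}
\[
L\longrightarrow\hG/\hG\;.
\]
This map is faithful, since a horizontal section that vanishes at $t=1$ is zero.

The next statement is a family version of the classification by Levelt filtrations \cite{Boa}.

\begin{prop}\label{prop:rh}
There is an isomorphism $\tL\cong\hB/\hB\times_{\hT}\Spec R$ over $\hG/\hG\times\Spec R$.
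\end{prop}
\begin{proof}
A point of $\tL$ is a connection together with a $\hB$-reduction at $t=0$ which is preserved by the residue. Suppose that this reduction has been extended modulo $t^n$, compatibly with $\theta$. Its lifts modulo $t^{n+1}$ form a torsor under $\hg/\hb$. Changing the lift changes the failure of compatibility through the operator $n+\ad a(0)$. This operator is triangular with diagonal entries $n+\alpha(\lambda)$, which are units in $R$. So the reduction extends uniquely. By Lemma \ref{lem:algebraise}, $\tL$ is thus the stack of finite $\hB$-connections with residue over $\lambda$, and monodromy gives a map $\tL\to\hB/\hB\times_{\hT}\Spec R$.

We show that this is an isomorphism by induction along a series of quotients of $\hB$ whose successive kernels are root groups. For $\hT$, every connection is locally gauge equivalent to $t\partial_t+\lambda$, and both sides are $*/\hT\times\Spec R$.

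Consider a step whose kernel is the root group of $-\alpha$. Locally on $S$, the lifts of a given connection form a torsor under the Picard stack of the upper row of the following diagram. The lifts of its monodromy form a torsor under that of the lower row.
\[
\begin{tikzcd}[column sep=huge]
S[t]\ar[r,"\theta=t\partial_t-\alpha"]\ar[d,"\mathrm{ev}_1"'] & S[t]\ar[d,"\mathrm{ev}_1\circ\varphi(\theta)"]\\
S\ar[r,"\exp(-2\pi i\alpha)-1"] & S
\end{tikzcd}
\qquad\qquad\varphi(x)=\frac{e^{2\pi ix}-1}{x}\;.
\]
By the formula for the exponential in an extension with abelian kernel, monodromy is equivariant for this map of complexes. It suffices to show that the map is a quasi-isomorphism, and we may take $S$ to be a local ring of $R$.

In $\cO(K)$, the function $\exp(-2\pi i\alpha)-1$ is a unit times $\prod_{|j|\leq m}(j-\alpha)$. At most one element $j-\alpha$ with $j\in\Z$ fails to be a unit in $S$. If there is none, both rows are acyclic. If there is one, then $j\geq0$ by the definition of $R$, and the upper row is quasi-isomorphic to its summand spanned by $t^j$. On this summand the vertical maps are $1$ and $\varphi(j-\alpha)$, and both are units.
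\end{proof}

\subsection{Sheaves on $\Par_\bG$}

\begin{defi}\label{def:par}
We put $\Par_K\coloneqq\LS\times_{\hG/\hG}L$ and
\[
\IndCoh(\Par_\bG)\coloneqq\lim_K\ \IndCoh(\Par_K)\otimes_A\D_K\;,
\]
where the transition functors are given by flat pullback.
\end{defi}

\begin{rem}
We explain why this models Scholze's stack. By \cite[Lem.\ 4.4]{CH}, the stack $\Div^1_\C$ is the union of two copies of $\mathbb{A}^{1,\an}/\G_m^\dagger$, which meet in $\C^{\times,\Betti}$. Its quotient $\Div^1_\R$ is therefore glued from one such copy and the Betti stack of the M\"obius band. An $L$-parameter in the sense of \cite[\S VII]{Sch} is thus a logarithmic connection on the line together with a square root $y\in{}^L\bG\smallsetminus\hG$ of its monodromy. Formal isomorphisms between holomorphic families of logarithmic connections converge. So $\Par_K$ classifies exactly these objects on complex analytic spaces over the interior of $K/W$.
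\end{rem}

\begin{lem}\label{lem:basechange}
Let $X$ be a quotient stack of finite type over $\hT$ with bounded structure sheaf, and put $X'=X\times_{\hT}\Spec R$. Then $\IndCoh(X)\otimes_\cQ R\cong\IndCoh(X')$.
\end{lem}
\begin{proof}
The natural functor is fully faithful by flat base change. For generation we may assume that $X$ is classical and reduced. By noetherian induction on $X$, we may then replace it by a smooth dense open substack. Now $X'$ is regular by Lemma \ref{lem:rings}(1), so its coherent complexes are perfect. As $X'\to X$ is affine, these are generated by pullbacks from $X$.
\end{proof}

Put $\St_R\coloneqq\St\times_{\hT\times\hT}\Spec R\otimes_AR$. By Proposition \ref{prop:rh}, this is the fibre product of $\tL$ with itself over $\hG/\hG\times\Spec A$. So $\QCoh(\St)_R=\QCoh(\St_R)$ is the category of endofunctors of $\QCoh(\tL)$ which are linear over $\QCoh(\hG/\hG)\otimes\Mod_A$, see \cite{BFN}. The monoidal functor
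\begin{equation}\label{eq:toqcoh}
\hH_R\longrightarrow\QCoh(\St_R)
\end{equation}
is an equivalence on objects that are bounded below. Indeed, this holds for $\IndCoh(\St)\to\QCoh(\St)$, and $R\otimes_AR$ has finite Tor-dimension over $\hT\times\hT$.

\begin{thm}\label{thm:spec}
There is a coalgebra $\hC\in\hH_R$ which satisfies \eqref{eq:galois}, is compatible with shrinking $K$, and has the following properties.
\begin{enumerate}
\item There is a descent pair
\[
\pi^*:\IndCoh(\Par_K)\rightleftarrows\IndCoh(\LS\times_{\hG/\hG}\hB/\hB)\otimes_\cQ R:\pi_*
\]
whose comonad is the action of $\hC$.
\item The object $\hC$ is bounded below. Its image under \eqref{eq:toqcoh} is $\cO_Z$, the kernel of the comonad $\pi^*\pi_*$ on $\QCoh(\tL)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $X$ be either $\LS$ or $\hB/\hB$, and write $X\times-$ for the fibre product over $\hG/\hG$. Put $\cC_X=\IndCoh(X\times\hB/\hB)$. Proposition \ref{prop:rh} and Lemma \ref{lem:basechange} give $\IndCoh(X\times\tL)=\cC_X\otimes_\cQ R$.

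By Lemma \ref{lem:springer}, the functor $\pi^*$ preserves coherent complexes. Its ind-extension has a continuous right adjoint $\pi_*$, which is the usual pushforward on objects bounded below. The projection formula shows that $(\pi^*,\pi_*)$ is a descent pair.

For $X=\hB/\hB$, the functor $\pi^*$ is linear for the left action of $\hH$, and so is $\pi_*$ by rigidity. Their comonad is a coalgebra $\hC\in\hH_R$ which satisfies (2).

For $X=\LS$, convolution preserves coherence, since $\hB/\hB$ is a smooth stack and is proper over $\hG/\hG$. We obtain a commutative square
\[
\begin{tikzcd}
\cC_\LS\otimes_{\hH}\IndCoh(\hB/\hB\times L)\ar[r]\ar[d,"\id\otimes\pi^*"'] & \IndCoh(\LS\times L)\ar[d,"\pi^*"]\\
\cC_\LS\otimes_{\hH}(\hH\otimes_\cQ R)\ar[r,"\cong"] & \IndCoh(\LS\times\tL)\;.
\end{tikzcd}
\]
It still commutes after passing to right adjoints of the vertical functors. This can be tested on products of two coherent objects, where it is base change for quasi-coherent sheaves. So the two vertical comonads agree, which proves (1).
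\end{proof}

\section{Comparison of the two coalgebras}

The following result is the main step in the proof. It depends only on $G$ and not on the real form.

\begin{thm}\label{thm:rigid}
Let $\Phi:\cH\to\hH$ be admissible. Then $\Phi(C)\cong\hC$ as coalgebras in $\hH_R$. The isomorphisms form a set, which is a torsor under $R^\times/A^\times$.
\end{thm}

We first locate $Z$ inside $\St_R$.

\begin{lem}\label{lem:support}
The map $Z\to\St_R$ is a closed immersion. Every quasi-coherent sheaf on $\St_R$ which sits in degree $0$ and has no $A$-torsion is an $\cO_Z$-module.
\end{lem}
\begin{proof}
Both stacks are proper over $\Spec R\times_{\Spec A}\tL$, so the map is proper. On classical truncations it is a monomorphism, because the monodromy map is faithful. It is therefore a closed immersion.

Over the generic point of $A$, the element $\exp(2\pi i\lambda)$ is regular with trivial stabiliser in $W$. There, both $Z$ and the classical truncation of $\St_R$ map isomorphically to $\Spec R\times_{\Spec A}\tL$. The ideal of $Z$ is thus $A$-torsion, and it kills every torsion-free sheaf.
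\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Put $X=\Phi(C)$. By Theorem \ref{thm:aut}(2), it is filtered by the objects $\Phi(\Delta_w)\otimes_{\cO(\hT)}R_w$. Each $R_w$ is a domain which is flat over $\cO(\hT)$. By admissibility, $X$ is therefore a coherent sheaf in degree $0$ without $A$-torsion. By Lemma \ref{lem:support}, it is a sheaf on $Z$.

By \eqref{eq:galois}, all convolution powers of $X$ and of $\hC$ sit in degree $0$. So we may work in $\QCoh(\St_R)$, and the mapping spaces between these powers are discrete. An isomorphism of coalgebras is then just an isomorphism of sheaves that respects the comultiplications; it automatically respects the counits.

\emph{Step 1: the action on $\cO$.} The only cochains of weight zero in $\bigwedge^\bullet\widehat{\fn}^*\otimes\cO(\hB)$ are the functions on $\hT$. Hence $R\Gamma(\hB/\hB,\cO)=\cO(\hT)$, and $\cO$ generates a full subcategory $\Mod_R\subset\QCoh(\tL)$. Since $\cO*\Phi(\Delta_w)\cong\cO$, the object $\varpi_*X=X(\cO)$ is filtered by the objects $\cO\otimes_RR_w$. Thus the comonad $X$ preserves $\Mod_R$. It acts there through the bimodule $P=H^0(Z,X)$, and we have
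\begin{equation}\label{eq:push}
\varpi_*X=\cO\otimes_{R\otimes_AR}P\qquad\text{on }\Spec R\times_{\Spec A}\tL\;.
\end{equation}
The $R\otimes_AR$-module $P$ is filtered by the $R_w$. It is therefore finitely generated, has full support, and is flat over either copy of $R$. By \eqref{eq:galois}, its comultiplication is a coassociative isomorphism
\begin{equation}\label{eq:cocycle}
\mathrm{pr}_{13}^*P\xrightarrow{\cong}\mathrm{pr}_{12}^*P\otimes\mathrm{pr}_{23}^*P
\end{equation}
of ordinary modules over $R\otimes_AR\otimes_AR$.

\emph{Step 2: trivialising $P$.} Let $d(x,y)\geq1$ be the dimension of the fibre of $P$ at a field-valued point $(x,y)$. Then \eqref{eq:cocycle} gives $d(x,z)=d(x,y)d(y,z)$. Taking $x=y=z$ shows that $d(x,x)=1$, and taking $z=x$ then shows that $d(x,y)=1$. Since $R\otimes_AR$ is reduced, $P$ is invertible.

An invertible module with a coassociative isomorphism \eqref{eq:cocycle} is the same as a $\G_m$-gerbe on $\Spec A$ with a section over $\Spec R$. By Lemma \ref{lem:rings}(3), the gerbe has a section over $A$. The two sections differ by a line bundle on $\Spec R$, which is trivial by the same lemma. In concrete terms, $P$ has a generator $\xi$ whose comultiplication is $\xi\otimes\xi$.

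\emph{Step 3: from $P$ to $X$.} The section $\xi$ defines a map $s:\cO_Z\to X$. By \eqref{eq:push} and Lemma \ref{lem:springer}, the map $\varpi_*s$ is an isomorphism. Its inverse $\varpi_*X\to\cO$ is adjoint to a map $s':X\to\varpi^!\cO$. Under
\[
\Hom(\cO_Z,\varpi^!\cO)=\Hom(\cO,\cO)=R\otimes_AR=H^0(Z,\cO_Z)\;,
\]
the composite $s's$ corresponds to $1$. So it generates this module over $H^0(Z,\cO_Z)$. As $\varpi^!\cO\cong\cO_Z$, it follows that $s's$ is an isomorphism.

Hence $X=\cO_Z\oplus X'$ with $\varpi_*X'=0$. Since $\varpi$ is generically an isomorphism, $X'$ is $A$-torsion. It is a summand of $X$, so it vanishes. Thus $s$ is an isomorphism.

\emph{Step 4: the comultiplication.} A map from $\cO_Z$ to a sheaf is determined by the image of the section $1$. For $\hC$, the comultiplication sends this section to its tensor square. For $X$, it sends $\xi$ to $\xi\otimes\xi$. So $s$ is an isomorphism of coalgebras.

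The same argument identifies the automorphisms of $\hC$ with the multiplicative $1$-cocycles in $(R\otimes_AR)^\times$. Since $\Pic(A)=0$, these form the group $R^\times/A^\times$.
\end{proof}

\section{The categorical correspondence}\label{sec:final}

We begin with the statement for an arbitrary real group.

\begin{thm}\label{thm:main}
Let $(\Phi,\Psi)$ be a Betti equivalence for $\bG$. Then there are compatible $\D_K$-linear equivalences
\[
\LL_K:\D(\Bun_\bG)_K\xrightarrow{\cong}\IndCoh(\Par_K)\otimes_A\D_K
\]
with $\pi^*\circ\LL_K\cong\Psi\circ\Loc$ and $\LL_K\circ\Sec\cong\pi_*\circ\Psi$. Their limit is an equivalence
\[
\LL:\D(\Bun_\bG)^\bd\xrightarrow{\cong}\IndCoh(\Par_\bG)\;.
\]
\end{thm}
\begin{proof}
By Theorem \ref{thm:aut}, Theorem \ref{thm:spec} and Lemma \ref{lem:descent}, the source and target of $\LL_K$ are the categories of comodules over $C$ and over $\hC$. The underlying categories are identified by $\Psi$. An isomorphism $\Phi(C)\cong\hC$ as in Theorem \ref{thm:rigid} thus gives $\LL_K$, together with the two stated compatibilities.

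It remains to choose these isomorphisms compatibly for the balls $K_n$ of radius $n$, with rings $A_n$ and $R_n$. The obstruction lies in $\lim^1R_n^\times/A_n^\times$, which is a quotient of $\lim^1R_n^\times$. Consider the exact sequences
\[
1\to\cO(K_n)^\times\to R_n^\times\to\Z^{I_n}\to0\;,
\]
where $I_n$ is the set of hyperplanes $\alpha+j=0$, $j\geq1$, that meet $K_n$. The tower on the right has surjective transition maps. The tower on the left is a quotient of $(\cO(K_n))_n$ through the exponential, and $\lim^1\cO(K_n)=H^1(\htt^\an,\cO)=0$. So the obstruction vanishes.
\end{proof}

We now turn to complex groups. Let $G_0$ be a connected reductive group over $\C$, and mark the objects attached to it by a subscript $0$. Let $\cH_\aff\supset\cH_0$ be its universal monodromic affine Hecke category. It is rigid. It has standard and costandard objects $\Delta_x$ and $\nabla_x$ indexed by the extended affine Weyl group, and $\Delta_x$ is inverse to $\nabla_{x^{-1}}$. We use the following result with complex coefficients.

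\begin{thm}[Dhillon--Taylor \cite{DT1,DT2}]\label{thm:dt}
There is a monoidal equivalence $\Phi_0:\cH_\aff\cong\hH_0$, linear over $\cO(\hT_0\times\hT_0)$, with the following properties.
\begin{enumerate}
\item For a dominant coweight $\mu$, the object $\Phi_0(\nabla_\mu)$ is the line bundle $\cO(\mu)$ on the diagonal. This line bundle is ample relative to $\hG_0/\hG_0$ if $\mu$ is strictly dominant.
\item The two Whittaker averaging functors correspond to the pushforwards along the two projections of $\St_0$. In particular, for $w\in W_0$, convolution with $\Phi_0(\Delta_w)$ or $\Phi_0(\nabla_w)$ on either side fixes $\cO\in\QCoh(\hB_0/\hB_0)$.
\end{enumerate}
\end{thm}

The maps $g\mapsto zg^{\pm1}$ induce automorphisms of $\hB_0/\hB_0\to\hG_0/\hG_0$ which preserve these properties. So the theorem also holds in the normalisation of \S\ref{ss:hecke}. Since the unit of $\hH_0$ has no negative self-extensions, linearity makes $\Phi_0$ a monoidal functor under $\cQ_0$.

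\begin{lem}\label{lem:admissible}
The restriction of $\Phi_0$ to $\cH_0$ is admissible.
\end{lem}
\begin{proof}
We suppress $\Phi_0$ from the notation. The argument uses convolution with very dominant costandard objects, as in \cite{Bez,DT2}.

Let $\mathcal{S}$ be the closure under extensions of the objects $\nabla_x[n]$ with $n\geq0$. For a simple reflection $s$, the object $\nabla_s*\nabla_s$ is an iterated extension of $\delta$, $\nabla_s$ and $\nabla_s[1]$. Hence $\nabla_y*\nabla_x$ is an iterated extension of objects $\nabla_{yx'}[n]$ with $x'\leq x$ and $n\geq0$. In particular, $\mathcal{S}$ is closed under convolution.

Fix $x$ and let $y$ be a sufficiently dominant coweight. Every $yx'$ then lies in $\nu W_0$ for a dominant coweight $\nu$, and $\nabla_{yx'}*\cO\cong\cO(\nu)$ by Theorem \ref{thm:dt}. So $\cO(y)\otimes(\nabla_x*\cO)$ sits in degrees $\leq0$. It follows that all of $\mathcal{S}*\cO$ sits in degrees $\leq0$.

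Let $F$ be $\Delta_w$ or $\nabla_w$ with $w\in W_0$, and let $\mu$ be strictly dominant. The element $\mu$ is the longest in one of the cosets $W_0\mu$ and $\mu W_0$. So one of $\Delta_w*\nabla_\mu$ and $\nabla_\mu*\Delta_w$ is costandard, and $\nabla_\mu*F*\nabla_\mu\in\mathcal{S}$ in both cases. Thus $F*\cO(\mu)$ sits in degrees $\leq0$ for all such $\mu$. By relative Serre vanishing and global generation, $F$ itself sits in degrees $\leq0$.

Finally, $\Delta_w$ is the monoidal dual of $\nabla_{w^{-1}}$. The projections of $\St_0$ have trivial relative dualising sheaf. So $\Delta_w$ is $R\mathcal{H}om(\nabla_{w^{-1}},\cO_{\St_0})$ with the two factors exchanged. It therefore also sits in degrees $\geq0$, and it is the dual of a coherent sheaf. It is torsion-free because $\St_0$ is flat over $\hT_0$. The remaining condition is Theorem \ref{thm:dt}(2).
\end{proof}

Now let $\bG=\operatorname{Res}_{\C/\R}G_0$. Then $\cY$ classifies $G_0$-bundles on $\PP^1_\C$ with trivialisations at $0$ and $\infty$. The category $\cC=\Shv(\cY/\tB)$ has a left action of $\cH_0$ at $0$ and a commuting right action of $\cH_\aff$ at $\infty$. Extension by zero from the locus of trivial bundles is an $\cH_0$-bilinear functor $j_!:\cH_0\to\cC$. The following Radon transform is well known, compare \cite{NY}.

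\begin{lem}\label{lem:radon}
The $(\cH_0,\cH_\aff)$-bilinear functor $\cH_\aff\to\cC$, $F\mapsto j_!\delta*F$, is an equivalence.
\end{lem}
\begin{proof}
The Birkhoff strata of $\cY/\tB$ are indexed by the extended affine Weyl group, and the stratum of $x$ has codimension $\ell(x)$. Let $\varepsilon_x$ be the $!$-extension of the universal local system on this stratum. These objects generate $\cC$. We ignore shifts.

We have $\varepsilon_1=\Delta_{w_0}*j_!\delta$, so it is enough to treat the functor $F\mapsto\varepsilon_1*F$. If $x<xs$, the strata of $x$ and $xs$ meet the $\PP^1$-fibres of type $s$ in an affine line and a point. Hence $\varepsilon_{xs}*\Delta_s\cong\varepsilon_x$. Elements of length zero permute the open strata. By induction, $\varepsilon_1*\nabla_x\cong\varepsilon_x$ for all $x$, so the image generates $\cC$.

The object $\varepsilon_1$ corepresents a stalk functor and is therefore compact. By rigidity, full faithfulness reduces to the maps $\Hom(\delta,\nabla_x)\to\Hom(\varepsilon_1,\varepsilon_x)$ being isomorphisms. Both sides vanish for $x\neq1$, and both are $\cO(\hT_0)$ for $x=1$.
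\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
We construct a Betti equivalence and apply Theorem \ref{thm:main}. Use the split real form of $G_0$ to write $G=G_0\times G_0$, with $B=B_0\times B_0$. Then $\cH=\cH_0\otimes\cH_0$ and $\hH=\hH_0\otimes\hH_0$. The map $\LS\to\hG/\hG$ is the diagonal of $\hG_0/\hG_0$, so $\LS\times_{\hG/\hG}\hB/\hB=\St_0$. Lemma \ref{lem:radon} and Theorem \ref{thm:dt} give an equivalence
\[
\Psi:\Shv(\cY/\tB)\cong\cH_\aff\cong\IndCoh(\St_0)
\]
of $\cH_0$-bimodules.

It remains to rewrite the left actions as right actions. The second factor of $G(\C)$ acts at $0$ through complex conjugation. So the second copy of $\cH_0$ acts by the left action composed with the anti-involution $\sigma$ induced by $g\mapsto\overline{g}^{-1}$. This map acts trivially on $\pi_1(T_0(\C))$, so $\sigma$ is the identity on $\cQ_0$. It also satisfies $\sigma(\Delta_w)\cong\Delta_{w^{-1}}$. On the spectral side, the second copy of $\hH_0$ acts by the left action composed with the anti-involution $\tau$ that exchanges the factors of $\St_0$.

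Thus $\Psi$ is linear for $\Phi=\Phi_0\otimes\tau\Phi_0\sigma$. This functor is admissible by Lemma \ref{lem:admissible} and Theorem \ref{thm:dt}(2).
\end{proof}

We can now state the second part of Corollary \ref{cor:reps} precisely. The characters of $T_0(\C)$ are the pairs $(\lambda_1,\lambda_2)\in\htt$ with $\lambda_1-\lambda_2\in X^*(T_0)$. The dominant ones in $K$ form the preimage $\Spec R'\subset\Spec R$ of the diagonal $\hT_0\subset\hT$. By the proof of Proposition \ref{prop:rh}, the stack of $\hB_0$-valued parameters with these residues is the middle term of
\[
\Spec R'\xleftarrow{\ a\ }\hB_0/\hB_0\times_{\hT_0}\Spec R'\xrightarrow{\ b\ }\Par_K\;.
\]
A gaseous $R'$-module $M$ is a family of characters of $T_0(\C)$. Let $\Ind M$ be its normalised real-analytic induction from $B_0(\C)$ to $G_0(\C)$. The assertion is that
\begin{equation}\label{eq:eis}
\LL_K(j_!\Ind M)\cong b_*a^*M\;,
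\end{equation}
where $j$ now denotes the open immersion $*/\bG(\R)^\la\to\Bun_\bG$.

\begin{proof}[Proof of Corollary \ref{cor:reps}]
The functor $j_!$ is fully faithful and commutes with restriction to each $K$. So $\LL\circ j_!$ is the required embedding.

For \eqref{eq:eis}, consider the object $j_!\delta\otimes M$ of $\cC\otimes_\cQ R\otimes_A\D_K$. It is supported on the closed $\bG(\R)$-orbit in the flag variety of $G$. The corresponding substack of $\cY^\Betti/B^\an$ is $*/B_0(\C)^\la$. Hence $\Sec(j_!\delta\otimes M)\cong j_!\Ind M$, with the normalisation supplied by the shift by $\rho$.

On the other hand, $\Psi(j_!\delta)$ is the structure sheaf of the diagonal of $\St_0$. So $\pi_*\Psi(j_!\delta\otimes M)\cong b_*a^*M$. The compatibility $\LL_K\circ\Sec\cong\pi_*\circ\Psi$ of Theorem \ref{thm:main} gives \eqref{eq:eis}.
\end{proof}

\begin{rem}\label{rem:hecke}
Passing to comodules is functorial in the $\cH$-module. So any pair of $\cH$-linear endofunctors matched by $\Psi$ descends to a pair of endofunctors matched by $\LL$. This reduces compatibility with Hecke operators at points of the Betti locus of $\Div^1$ to the same property of $\Psi$. For complex groups, these operators are given by Gaitsgory's central sheaves \cite[\S6]{Tay}, which $\Phi_0$ sends to vector bundles on the diagonal \cite{DT2}. Hecke operators at the Hodge--Tate point are not of this form, and we make no claim about them.
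\end{rem}

\end{document}
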